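\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{dfn}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{remk}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathcal Z}
\newcommand{\ZF}{\mathcal Z_{\mathbf F}}
\newcommand{\Zf}{\mathcal Z_{\mathcal F}}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathbf M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\e}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\mdiv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\lip}{Lip}
\DeclareMathOperator{\tr}{tr}

\title{Mean curvature flows of a sweepout in arbitrary codimension,\\ and eternal Brakke flows through prescribed points}
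\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Varifolds; Brakke flow; min-max theory; volume spectrum; eternal solutions.}

\begin{document}

\begin{abstract}
We show that mean curvature flow can be run through singularities on a whole family of cycles, in any dimension and codimension, without losing the topology of the family. On the space of $k$-cycles modulo $2$ of a closed Riemannian manifold $M^n$, we construct continuous time-discrete flows whose velocity solves a variational inequality with a Lipschitz constraint. We prove that all their limits are integral Brakke flows. It follows that every sweepout has a slice from which a Brakke flow lives forever with mass at least the width, and that eternal Brakke flows detect each cohomology class of the space of cycles at its min-max level. In particular, through any $p$ points of $M\times\R$ passes an eternal integral Brakke flow whose mass is at most the $p$-width, a bound of optimal order $p^{(n-k)/n}$. We also obtain connecting orbits that end at a prescribed locally minimizing submanifold.
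\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n$, and let $1\le k<n$. A smooth family $(\Sigma_t)$ of closed $k$-dimensional submanifolds of $M$ is a mean curvature flow if its normal velocity equals its mean curvature vector $H$. In that case
\[
\frac{d}{dt}\mathcal H^k(\Sigma_t)=-\int_{\Sigma_t}|H|^2\,d\mathcal H^k .
\]
The motion is the $L^2$ gradient flow of the area, and its rest points are the minimal submanifolds.

The gradient flow of a function on a closed manifold moves all initial points at once, continuously. Morse theory rests on this fact. A topologically nontrivial family cannot be pushed below its min-max level, and it accumulates on a set of complete trajectories that retains its topology. Grayson~\cite{Gra} used curve shortening in this way for embedded curves on surfaces. In higher dimensions the flow develops singularities, and the min-max theory of Almgren and Pitts~\cite{Alm65,Pi} relies on other deformations.

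The flow can be continued beyond singularities by several methods:
\begin{itemize}
\item the schemes of Brakke~\cite{Br} and of Kim \& Tonegawa~\cite{KT}, which alternate a smoothed motion with a desingularization step;
\item elliptic regularization~\cite{Il94} and minimizing movements~\cite{ATW,DGS}, which solve minimization problems;
\item level sets~\cite{ES,CGG,AS}, which produce evolving closed sets without control of the area;
\item phase fields, namely the Allen--Cahn equation in codimension one~\cite{Il93,To} and the $U(1)$-Higgs flow in codimension two~\cite{PPS}.
\end{itemize}
We use Brakke's notion of solution.

\begin{dfn}[Brakke flow]\label{def:brakke}
A family $(\mu_t)_{t\in I}$ of Radon measures on $M$ with bounded mass is an integral Brakke flow if:
\begin{enumerate}
\item for a.e.\ $t$, $\mu_t=\|V_t\|$ for an integral $k$-varifold $V_t$ with generalized mean curvature $H$ in $M$, and $H\in L^2(d\mu_t\,dt)$;
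\item for all $s\le t$ in $I$ and all smooth $\phi:M\times[s,t]\to[0,\infty)$,
\begin{equation}\label{eq:brakke}
\mu_t(\phi_t)-\mu_s(\phi_s)\le\int_s^t\!\!\int\big(-\phi|H|^2+\nabla\phi\cdot H+\partial_r\phi\big)\,d\mu_r\,dr .
\end{equation}
\end{enumerate}
The flow is eternal if $I=\R$. It passes through $(y,t)$ if this point lies in its spacetime support, that is, in the closure of $\bigcup_r\spt\mu_r\times\{r\}$.
\end{dfn}

A Brakke flow may vanish at any moment, so the definition carries no topology by itself. As in~\cite{Il94,Wh09}, we couple the flow with a continuous path of cycles. Let $\Z$ be the set of $k$-cycles modulo $2$ of finite mass in $M$. For an integral varifold $V$, let $[V]$ be the chain obtained by reducing its multiplicity modulo $2$.

\begin{dfn}[Enhanced flow]\label{def:enhanced}
An enhanced flow is a pair $(\mu_t,T_t)_{t\in I}$ consisting of an integral Brakke flow and a flat-continuous path in $\Z$, such that $\|T_t\|\le\mu_t$ for all $t$ and $T_t=[V_t]$ for a.e.\ $t$. It starts from $T$ if $I=[0,\infty)$, $T_0=T$ and $\mu_0=\|T\|$.
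\end{dfn}

The problem studied here is whether these weak flows retain the Morse-theoretic property of a gradient flow: \emph{can a continuous family of cycles be evolved by integral Brakke flows in such a way that its topology survives?} Weak flows are not unique and cannot be expected to depend continuously on the initial cycle. What one needs is a continuous approximation whose limits are integral Brakke flows.

Desingularization and minimization both involve discontinuous choices, so the first two methods above treat one initial datum at a time. Phase fields are continuous in the data. They have been used in min-max arguments by De Philippis \& Pigati~\cite{DP1}, and to construct eternal flows of hypersurfaces by Chen \& Gaspar~\cite{CG1} and Chen~\cite{Ch}; but the integrality results quoted above concern codimensions one and two only. Further results on flow lines, in the smooth or hypersurface setting, are in~\cite{CM,BCW,CG2}. In arbitrary codimension, Buet, Leonardi, Masnou \& Sagueni~\cite{BLMS} omit the desingularization step from Brakke's scheme and obtain approximate flows that are continuous in the initial varifold. Their limit satisfies Brakke's inequality under a rectifiability assumption, and its integrality is not established. To our knowledge, the problem was open in every codimension larger than two.

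\medskip
We solve it for all $k$ and $n$, with no assumption on the metric. Write $\omega(\alpha)$ for the min-max width of a cohomology class $\alpha$ of the space of cycles, and $\omega_p$ for the $p$-width (see Section~\ref{sec:widths}). Our results are the following.
\begin{itemize}
\item Every continuous family of cycles is evolved by a compact set of enhanced flows that retains the cohomology of the parameter space. One of these flows has mass at least the width of the family for all time (Theorem~\ref{thm:family}).
\item The eternal enhanced flows of mass at most $\omega(\alpha)$ detect $\alpha$ (Theorem~\ref{thm:attractor}).
\item Through any $p$ points of $M\times\R$ passes an eternal integral Brakke flow of mass at most $\omega_p\le Cp^{(n-k)/n}$, and this order is optimal (Theorem~\ref{thm:points}).
\item A nondegenerate minimal submanifold that is a strict local minimizer of the mass, and that can be joined to another cycle of no larger mass, is the forward limit of a nonconstant eternal flow (Theorem~\ref{thm:orbit}).
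\end{itemize}
We are not aware of an earlier statement of the third result even for hypersurfaces. We make no claim of uniqueness or regularity for these flows, and $\mu_t$ may be strictly larger than $\|T_t\|$.

As in~\cite{BLMS}, we iterate push-forwards by diffeomorphisms close to the identity and perform no desingularization. The velocity, however, is not a mollified mean curvature. It almost minimizes $\delta V(X)+\frac12\int|X|^2\,d\|V\|$ under a large bound on the Lipschitz constant of $X$. Such a velocity sees all scales at once. The part of the first variation that it does not account for is small in the dual of $C^1$, and this turns out to be enough for integrality.

Several other ingredients have known origins. Patching vector fields by a partition of unity comes from the pull-tight of~\cite{Alm65,Pi}. The proof of integrality uses Allard's method of projections~\cite{Al86} (see also~\cite{DP2}) and White's parity argument~\cite{Wh09}. Testing a positive tensor against a solution of a Monge--Amp\`ere equation is an idea found in~\cite{Se}, and Lipschitz fields with large divergence on small sets are studied in~\cite{DMM}. The passage to the limit follows~\cite{Il94}, and the cup product argument is that of Gromov and Guth~\cite{Gro,Gu}.

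\medskip
The paper is organized as follows.
\begin{enumerate}[nosep]
\item Section~\ref{sec:prelim} fixes the notation and states the results that we quote.
\item In Section~\ref{sec:scheme} we define the time-discrete flows, and we prove their continuity and an approximate Brakke inequality.
\item In Section~\ref{sec:integral} we extend Allard's compactness theorem to errors that are small in the dual of $C^1$.
\item In Section~\ref{sec:limit} we show that every limit of time-discrete flows is an enhanced flow.
\item Section~\ref{sec:morse} contains the four results listed above.
\item The appendix contains two lemmas on functions in $\R^k$.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
\begin{itemize}
\item $M$ is isometrically embedded in $\R^N$, and $\Pi$ is the nearest point projection from a tubular neighborhood onto $M$.
\item $B_r(x)$ is an open Euclidean ball and $B^M_r(y)$ is an open geodesic ball.
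\item A $k$-plane $S$ is identified with the orthogonal projection onto it. We write $S^\perp=I-S$ and $\mdiv_SY=\tr(S\,DY)$.
\item Vector fields on $M$ are tangent to $M$ and are viewed as maps into $\R^N$. We set $\|X\|_1=\sup|X|+\lip X$, where $\lip$ refers to the Riemannian distance.
\item Cohomology has coefficients in $\mathbb Z_2$, and is singular unless stated otherwise.
\end{itemize}

\subsection{Varifolds and cycles}
We refer to~\cite{Si} for varifolds and to~\cite{Fl} for flat chains. A varifold $V$ has weight $\|V\|$ and first variation $\delta V(Y)=\int\mdiv_SY\,dV$. A cycle $T\in\Z$ is rectifiable. It defines a varifold $|T|$ of multiplicity one, with weight $\|T\|$ and mass $\M(T)$. We write $\F$ for the flat norm. Under flat convergence the mass in any open set is lower semicontinuous, and the sets $\{\M\le m\}$ are compact.

We denote by $\Zf$ the set $\Z$ with the flat topology. We denote by $\ZF$ the same set with the finer metrizable topology in which $T_i\to T$ means that $\F(T_i-T)\to0$ and $|T_i|\to|T|$ as varifolds.

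We use the following classical facts.
\begin{enumerate}[label=(V\arabic*)]
\item\label{V1} A varifold with locally bounded first variation and positive lower $k$-density almost everywhere is rectifiable~\cite{Al72}.
\item\label{V2} A limit of integral varifolds with bounded masses and bounded total first variations is integral~\cite{Al72}.
\item\label{V3} The mean curvature of an integral varifold is almost everywhere perpendicular to its tangent plane~\cite[5.8]{Br}.
\item\label{V4} (Clearing out.) There are $\rho_0,c_1,c_2>0$, depending only on $M$, such that an eternal integral Brakke flow passing through $(y,t)$ satisfies
\[
\mu_{t-c_1\rho^2}\big(B^M_\rho(y)\big)\ge c_2\rho^k\qquad\text{for }0<\rho\le\rho_0 .
\]
See \cite[6.3]{Br} and \cite[12.2]{Il94}; a Riemannian ambient space only adds a bounded forcing term in $\R^N$, as in~\cite{Wh05}.
\end{enumerate}

\subsection{Families and widths}\label{sec:widths}
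A \emph{family} is a continuous map $\Phi:\Lambda\to\ZF$ on a compact metric space. For $\alpha\in H^*(\Zf)$ we set
\[
\omega(\alpha)=\inf\Big\{\max_{z\in\Lambda}\M(\Phi(z)):\ \Phi\text{ is a family on a finite simplicial complex }\Lambda,\ \Phi^*\alpha\ne0\Big\}.
\]

By Almgren's isomorphism theorem~\cite{Alm62,GL}, the space of $k$-cycles modulo $2$ of $S^n$ is weakly a $K(\mathbb Z_2,n-k)$. Let $\bar\lambda$ be its fundamental class. There is $c_n>0$ such that every flat-continuous map on a finite complex that detects $\bar\lambda$ takes a value of mass at least $c_n$, see~\cite{Gu,GL}.

Let $B\subset M$ be a small geodesic ball. Let $g:M\to S^n$ be a smooth map that is constant outside $B$ and sends $B$ diffeomorphically onto the complement of that point. We set $\lambda=(g_\#)^*\bar\lambda$, as in~\cite{GT}. Any two such maps are homotopic up to a reflection of $S^n$, so $\lambda$ does not depend on $B$ or $g$. Since $\M(g_\#T)\le(\lip g)^k\|T\|(B)$, we obtain:
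\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} For each small ball $B$ there is $c(B)>0$ with the following property. If $\Phi$ is a family on a finite complex and $\|\Phi(z)\|(B)<c(B)$ for all $z$ in an open set $U$, then $\Phi^*\lambda$ vanishes on $U$.
\end{enumerate}

The $p$-width is $\omega_p=\omega(\lambda^p)$. It is often defined with flat-continuous maps that have no concentration of mass. Such a map can be approximated, within its homotopy class, by maps continuous in the mass norm, with an arbitrarily small increase of the maximal mass~\cite[Section 2]{LMN}. The two definitions therefore agree, and the estimate of Gromov and Guth~\cite{Gro,Gu,LMN} reads
\begin{equation}\label{eq:guth}
\omega_p\le C(M)\,p^{(n-k)/n}.
\end{equation}

\section{Definition and continuity of time-discrete flows}\label{sec:scheme}

In this section we construct, for each large integer $j$, a continuous deformation $\Psi_j$ of the whole space $\ZF$. Subsection~\ref{sub:deform} shows that the first variation is continuous in a strong sense. This allows us to select a velocity continuously in Subsection~\ref{sub:velocity}. The flow is defined and estimated in Subsection~\ref{sub:flow}.

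\subsection{Preliminaries on small deformations}\label{sub:deform}
For a Lipschitz vector field $X$ on $M$ and small $s\in\R$, let
\[
f^s_X(x)=\Pi\big(x+sX(x)\big).
\]
If $T\in\Z$, then $X$ is differentiable along the tangent plane of $T$ at $\|T\|$-a.e.\ point. Hence $\delta|T|(X)$ is well defined.

\begin{lemma}\label{lem:deform}
There are $c_0,C>0$, depending only on $M$, with the following property. Let $\|X\|_1,\|X'\|_1\le K$ and $|s|,|s'|\le c_0/K$. Then $f^s_X$ is a bi-Lipschitz homeomorphism of $M$, and a $C^1$ diffeomorphism if $X$ is $C^1$. For $T,T'\in\Z$ and $\phi\in C^2(M)$,
\begin{gather}
\Big|\|f^s_{X\#}T\|(\phi)-\|T\|(\phi)-s\int(\phi\mdiv_SX+\nabla\phi\cdot X)\,d|T|\Big|\le Cs^2K^2\|\phi\|_{C^2}\M(T),\label{eq:taylor}\\
\F\big(f^s_{X\#}T-f^{s'}_{X'\#}T'\big)\le C\int|sX-s'X'|\,d\|T\|+C\,\F(T-T').\label{eq:flat}
\end{gather}
\end{lemma}

\begin{proof}
The map $f^s_X-\mathrm{id}$ has Euclidean Lipschitz constant at most $C|s|K\le\frac12$. Thus $f^s_X$ is bi-Lipschitz onto its image, which is open and closed in $M$.

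Let $S\subset T_xM$ be a plane along which $X$ is differentiable. On $S$ we have $Df^s_X=D\Pi(x+sX)(I+sDX)$. Differentiating the identity $D\Pi(x)X(x)=X(x)$ along $S$, we see that this equals $I+sDX+O(s^2K^2)$. The tangential Jacobian is therefore $1+s\mdiv_SX+O(s^2K^2)$. Moreover $f^s_X(x)=x+sX(x)+O(s^2K^2)$. As $f^s_X$ is injective, no cancellation occurs in the push-forward, and \eqref{eq:taylor} follows from the area formula.

For \eqref{eq:flat}, apply the homotopy formula to $T$ and $(\sigma,x)\mapsto\Pi(x+(1-\sigma)sX+\sigma s'X')$, and use that $f^{s'}_{X'}$ has bounded Lipschitz constant.
\end{proof}

Varifold convergence alone gives convergence of the first variation on each fixed vector field. For cycles converging in $\ZF$, this convergence is uniform on bounded sets of $C^1$.

\begin{lemma}\label{lem:cont}
If $T_i\to T$ in $\ZF$, then for every $K$,
\[
\sup_{\|X\|_1\le K}\big|\delta|T_i|(X)-\delta|T|(X)\big|\to0 .
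\]
\end{lemma}

\begin{proof}
Let $\|X_i\|_1\le K$. After passing to a subsequence, $X_i$ converges uniformly to some $X$ with $\|X\|_1\le K$. Fix a small $s$ of either sign. By \eqref{eq:flat}, $f^s_{X_i\#}T_i\to f^s_{X\#}T$ in the flat norm. The lower semicontinuity of the mass and \eqref{eq:taylor} give
\[
\M(T)+s\,\delta|T|(X)\le\liminf_i\big(\M(T_i)+s\,\delta|T_i|(X_i)\big)+Cs^2K^2\M(T).
\]
We have $\M(T_i)\to\M(T)$. Dividing by $|s|$ and letting $s\to0$ from both sides, we get $\delta|T_i|(X_i)\to\delta|T|(X)$. The same argument for the constant sequence $T$ gives $\delta|T|(X_i)\to\delta|T|(X)$. Hence $\delta|T_i|(X_i)-\delta|T|(X_i)\to0$, which proves the lemma.
\end{proof}

\subsection{Constrained mean curvature: definition and properties}\label{sub:velocity}
Let $\cK_j$ be the symmetric convex set of $C^1$ vector fields on $M$ such that
\[
\sup|X|\le j\qquad\text{and}\qquad\lip X\le j^2 .
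\]
For $T\in\Z$ and vector fields $X,Y$, we set
\[
\ell_{T,X}(Y)=\delta|T|(Y)+\int X\cdot Y\,d\|T\| .
\]
The functional $\ell_{T,X}$ vanishes exactly when $X$ is the mean curvature of $T$.

\begin{prop}[Continuous choice of a velocity]\label{prop:velocity}
There is a map $h_j:\ZF\to\cK_j$, continuous for the $C^1$ topology, such that $h=h_j(T)$ satisfies
\begin{equation}\label{eq:VI}
\ell_{T,h}(h-Y)\le j^{-2}\qquad\text{for all }Y\in\cK_j .
\end{equation}
\end{prop}

\begin{proof}
For $X\in\cK_j$ let $g(T,X)=\sup_{Y\in\cK_j}\ell_{T,X}(X-Y)$. This function is convex in $X$, since it is the sum of $\int|X|^2\,d\|T\|$ and a supremum of affine functions. For fixed $X$ it is continuous in $T$. This follows from Lemma~\ref{lem:cont} and from the fact that the functions $X\cdot(X-Y)$, $Y\in\cK_j$, are bounded and equi-Lipschitz.

We claim that $\inf_Xg(T,X)\le0$. The functional $J(X)=\delta|T|(X)+\frac12\int|X|^2\,d\|T\|$ is bounded below on $\cK_j$. Given $s\in(0,1)$, choose $X$ with $J(X)\le\inf_{\cK_j}J+s^2$. For every $Y\in\cK_j$,
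\[
-s^2\le J\big(X+s(Y-X)\big)-J(X)=s\,\ell_{T,X}(Y-X)+\frac{s^2}2\int|Y-X|^2\,d\|T\| .
\]
Thus $g(T,X)\le s(1+2j^2\M(T))$, and the claim follows.

The open sets $\{T:g(T,X)<j^{-2}\}$, $X\in\cK_j$, therefore cover the metrizable space $\ZF$. Take a locally finite partition of unity $(\chi_i)$ subordinate to this cover, with corresponding fields $X_i$. By convexity, $h_j(T)=\sum_i\chi_i(T)X_i$ satisfies \eqref{eq:VI}.
\end{proof}

We fix such a map for each $j$. Given $T$, we write $h=h_j(T)$ and $\ell=\ell_{T,h}$, and we define
\[
R=j^{-2}-\ell(h),\qquad G=R+\int|h|^2\,d\|T\|,\qquad
\cB(\phi)=\int\big(-\phi|h|^2+S^\perp\nabla\phi\cdot h\big)\,d|T| .
\]
The next lemma says that $G$ is the rate of loss of mass, and that $R/j$ bounds the difference between $h$ and the mean curvature in the dual of $C^1$.

\begin{lemma}\label{lem:velocity}
We have $R\ge0$ and $\delta|T|(h)=j^{-2}-G$. For every $C^1$ vector field $Y$ and every smooth $\phi:M\to[0,1]$,
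\begin{gather}
|\ell(Y)|\le j^{-1}R\,\|Y\|_1,\label{eq:residual}\\
\int(\phi\mdiv_Sh+\nabla\phi\cdot h)\,d|T|\le\cB(\phi)+j^{-2}+j^{-1}\|\nabla\phi\|_\infty R .\label{eq:local}
\end{gather}
\end{lemma}

\begin{proof}
The formula for $\delta|T|(h)$ is a rewriting of the definitions. Inequality \eqref{eq:VI} states that $-\ell(Y)\le R$ on $\cK_j$. By symmetry, $|\ell(Y)|\le R$ on $\cK_j$, and in particular $R\ge0$. Every $C^1$ field with $\|Y\|_1\le j$ belongs to $\cK_j$, which gives \eqref{eq:residual}.

Let $a=\|\nabla\phi\|_\infty/j$ and $Y=(1-\phi)h/(1+a)$. Then $|Y|\le j$ and $\lip Y\le(j^2+j\|\nabla\phi\|_\infty)/(1+a)=j^2$, so $Y\in\cK_j$. Since $h-Y=(\phi+a)h/(1+a)$, inequality \eqref{eq:VI} yields
\[
\ell(\phi h)\le(1+a)j^{-2}-a\,\ell(h)=j^{-2}+aR .
\]
The left-hand side of \eqref{eq:local} equals $\delta|T|(\phi h)+\int S^\perp\nabla\phi\cdot h\,d|T|=\ell(\phi h)+\cB(\phi)$, so \eqref{eq:local} follows.
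\end{proof}

\subsection{Definition of the time-discrete flow, and first estimates}\label{sub:flow}
We take the time step $\tau=j^{-7}$. From now on $j$ is so large that $2j^2\tau\le c_0$.

\begin{dfn}[Time-discrete flow]
Set $\Psi_j(T,0)=T$. For $i=0,1,2,\dots$ and $0\le s\le\tau$, set
\[
\Psi_j(T,i\tau+s)=f^s_{h\#}\Psi_j(T,i\tau),\qquad\text{where }h=h_j\big(\Psi_j(T,i\tau)\big).
\]
\end{dfn}

The push-forward of a varifold is jointly continuous in the varifold and in the $C^1$ diffeomorphism. Together with \eqref{eq:flat} and Proposition~\ref{prop:velocity}, this shows that
\begin{equation}\label{eq:continuous}
\Psi_j:\ZF\times[0,\infty)\to\ZF\quad\text{is continuous.}
\end{equation}

Given $T$, we write $T^j_t=\Psi_j(T,t)$. We denote by $V^j_t$, $h^j_t$, $R^j_t$, $G^j_t$ and $\cB^j_t$ the varifold and the quantities of Subsection~\ref{sub:velocity} that are associated with the cycle at the last grid time $i\tau\le t$.

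\begin{prop}\label{prop:estimates}
Let $\M(T)\le m$ and $0\le s\le t\le2j$. Then
\begin{gather}
\M(T^j_t)+\int_s^tG^j_r\,dr\le\M(T^j_s)+\frac Cj,\label{eq:mass}\\
\F(T^j_t-T^j_s)\le C\sqrt{t-s},\label{eq:holder}
\end{gather}
and, for every smooth $\phi:M\times[s,t]\to[0,1]$,
\begin{equation}\label{eq:approxbrakke}
\|T^j_t\|(\phi_t)-\|T^j_s\|(\phi_s)\le\int_s^t\Big(\cB^j_r(\phi_r)+\|V^j_r\|(\partial_r\phi)\Big)\,dr+\frac{C_\phi}j .
\end{equation}
Here $C$ depends only on $M$ and $m$, and $C_\phi$ depends also on $\|\phi\|_{C^3}$.
\end{prop}

\begin{proof}
Let $[a,b]\subset[i\tau,(i+1)\tau]$. By \eqref{eq:taylor} with $K=2j^2$ and Lemma~\ref{lem:velocity},
\[
\M(T^j_b)-\M(T^j_a)=(b-a)(j^{-2}-G^j_{i\tau})+O\big(\tau^2j^4\M(T^j_{i\tau})\big).
\]
There are at most $2j/\tau$ steps, and $(2j/\tau)\,\tau^2j^4=2j^{-2}$. Since $G\ge0$, the discrete Gronwall inequality bounds the mass by $C$ on $[0,2j]$. Summing over the steps then gives \eqref{eq:mass}.

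By \eqref{eq:flat} we have $\F(T^j_t-T^j_s)\le C\int_s^t\int|h^j_r|\,d\|V^j_r\|\,dr$. Thus \eqref{eq:holder} follows from \eqref{eq:mass} and the Cauchy--Schwarz inequality.

Finally, write
\[
\|T^j_b\|(\phi_b)-\|T^j_a\|(\phi_a)=\big(\|T^j_b\|-\|T^j_a\|\big)(\phi_b)+\int_a^b\|T^j_a\|(\partial_r\phi)\,dr .
\]
Expand the first term by \eqref{eq:taylor}. Then replace $\phi_b$ by $\phi_r$, and $\|T^j_a\|$ by $\|V^j_r\|$. Up to an error of at most $C_\phi\tau^2j^4$, the expression becomes
\[
\int_a^b\!\!\int\big(\phi_r\mdiv_Sh^j_r+\nabla\phi_r\cdot h^j_r+\partial_r\phi\big)\,dV^j_r\,dr .
\]
We apply \eqref{eq:local} and sum over the steps. Since $\int_0^{2j}R^j_r\,dr\le C$ by \eqref{eq:mass}, we obtain \eqref{eq:approxbrakke}.
\end{proof}

\section{Integrality under a weak bound on the first variation}\label{sec:integral}

Estimate \eqref{eq:residual} does not bound the first variation as a measure, so \ref{V2} cannot be applied to the time-discrete flows. The monotonicity formula is not available either. The following theorem replaces \ref{V2}. Its proof uses the two lemmas of the appendix.

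\begin{theo}[Integrality]\label{thm:integral}
Let $T_j\in\Z$. Assume that $T_j\to T$ in the flat norm and that $|T_j|\to V$ as varifolds. Assume also that
\begin{equation}\label{eq:weak}
\big|\delta|T_j|(Y)\big|\le\int|Y|\,d\nu_j+\e_j\|Y\|_{C^1}\qquad\text{for all }Y\in C^1_c(\R^N;\R^N),
\end{equation}
where the $\nu_j$ are measures with bounded total mass and $\e_j\to0$. Then $V$ is integral and $[V]=T$.
\end{theo}

\begin{proof}
Let $\mu=\|V\|$. After passing to a subsequence, we may assume that $\nu_j\rightharpoonup\nu$ and $\sum_j\F(T_j-T)<\infty$. Then $\|\delta V\|\le\nu$ and $\|T\|\le\mu$.

\smallskip
\noindent{\bf Step 1:} We prove that, for every ball,
\begin{equation}\label{eq:MS}
\mu\big(\overline B_{r/2}(x)\big)\le C\,\mu\big(\overline B_r(x)\big)^{1/k}\Big(r^{-1}\mu\big(\overline B_r(x)\big)+\nu\big(\overline B_r(x)\big)\Big),\qquad C=C(N).
\end{equation}
Take $x=0$. Let $\chi$ be a smooth cutoff supported in $B_r$, with $0\le\chi\le1$, $\chi=1$ on $B_{2r/3}$ and $|\nabla\chi|\le4/r$. Fix $j$, a $k$-plane $P$, and a number $a>m_j:=\|T_j\|(\overline B_r)$. Let $Q$ be a compact subset of the part of the rectifiable set of $T_j$ that lies in $\overline B_r$. Its projection $E=P(Q)$ has $\mathcal L^k(E)\le m_j<a$. Let $\xi$ be the field on $P\cap\overline B_r$ given by Lemma~\ref{lem:expand}, and set $Y(y)=\chi(y)\,\xi(Py)$. Then
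\[
\mdiv_SY=\chi\tr(PSP\,D\xi)+S\nabla\chi\cdot\xi .
\]
The first term is nonnegative, because $PSP$ and $D\xi$ are positive semidefinite. If $\|S-P\|\le\frac12$, then $PSP\ge\frac34P$, so on $Q\cap B_{2r/3}$ the first term is at least $\frac38$. Since $|\xi|\le Ca^{1/k}$ and $\|D\xi\|\le1$, assumption \eqref{eq:weak} gives
\[
|T_j|\Big(\big\{(y,S):y\in Q\cap B_{2r/3},\ \|S-P\|\le\tfrac12\big\}\Big)
\le Ca^{1/k}\Big(\frac{m_j}r+\nu_j(\overline B_r)\Big)+C\e_j\Big(1+a^{1/k}+\frac{a^{1/k}}r\Big).
\]
Take the supremum over $Q$, let $a\downarrow m_j$, and sum over a finite $\frac12$-net of planes $P$. This bounds $\|T_j\|(B_{2r/3})$. Letting $j\to\infty$ we obtain \eqref{eq:MS}.

\smallskip
\noindent{\bf Step 2:} We show that $V$ is rectifiable. By the differentiation theorem for Radon measures, $\mu$-a.e.\ $x$ satisfies
\[
\limsup_{r\to0}\frac{\nu(\overline B_r(x))}{\mu(\overline B_r(x))}<\infty\qquad\text{and}\qquad\liminf_{r\to0}\frac{\mu(\overline B_r(x))}{r^N}>0 .
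\]
Fix such a point and let $\Theta(r)=r^{-k}\mu(\overline B_r(x))$. By the first property and \eqref{eq:MS},
\[
\Theta(r/2)\le C_1\Theta(r)^{1+1/k}\qquad\text{for }r\le r_x,\qquad\text{with }C_1=C_1(N).
\]
Suppose that $C_1\Theta(r)^{1/k}\le2^{-N-1}$ for some $r\le r_x$. By induction, $\Theta(2^{-i}r)\le2^{-(N+1)i}\Theta(r)$ for all $i$, which contradicts the second property. Hence the lower density at $x$ is positive, and \ref{V1} applies.

\smallskip
\noindent{\bf Step 3:} We blow up at a typical point. The varifold $V$ and the chain $T$ are rectifiable, and $\|T\|\le\mu$. Therefore $\mu$-a.e.\ $x$ has the following properties:
\begin{itemize}
\item the blow-ups of $V$ at $x$ converge to a plane $P$ with constant multiplicity $\theta\in(0,\infty)$;
\item $\nu(\overline B_r(x))=O(r^k)$;
\item $\M\big((T-e[\Gamma])\res B_r(x)\big)=o(r^k)$, where $e\in\{0,1\}$ is the multiplicity of $T$ at $x$ and $\Gamma$ is a $C^1$ submanifold tangent to $P$ at $x$.
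\end{itemize}
It suffices to prove that $\theta$ is an integer congruent to $e$ modulo $2$.

By slicing, $T_j\res B_r(x)\to T\res B_r(x)$ in the flat norm for a.e.\ $r$. Choose such radii $r_i\to0$. Then choose $j_i$ so large that the rescaled cycles $\widetilde T_i=r_i^{-1}(T_{j_i}-x)$ satisfy:
\begin{enumerate}[label=(\alph*)]
\item $|\widetilde T_i|$ converges to the plane $P$ with multiplicity $\theta$;
\item $\big|\delta|\widetilde T_i|(Y)\big|\le o(1)\|Y\|_{C^1}$, uniformly over the fields $Y$ supported in $B_1$;
\item the number $N_i(y)$ of points of $\widetilde T_i\res B_1$ that project to $y$ is congruent to $e$ modulo $2$ on $\Omega:=P\cap B_{1/4}$, outside a set of measure $o(1)$.
\end{enumerate}
For (b), we used that $r_i^{1-k}\nu(\overline B_{r_i}(x))\to0$. For (c), we used that $P_\#(\widetilde T_i\res B_1)$ has multiplicity $N_i$ modulo $2$, and that the flat norm of a $k$-chain in $P$ equals its mass.

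\smallskip
\noindent{\bf Step 4:} We show that $N_i\to\theta$ locally in measure on $\Omega$. Let $\chi$ be a smooth cutoff supported in $B_1$, with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. Let $u_i(y)$ be the sum of $\chi$ over the points of $\widetilde T_i$ that project to $y$. By the area formula,
\[
\int_Pu_i\,\psi\,dy=\int\chi(z)\,\psi(Pz)\,J_SP\,d|\widetilde T_i|(z,S)
\]
for every bounded Borel function $\psi$, where $J_SP$ is the Jacobian of $P$ restricted to $S$. By (a), the sequence $u_i$ is bounded in $L^1(\Omega)$ and converges to $\theta$ in distributions.

The compact set $A=\{z\in\overline B_1\setminus B_{1/2}:Pz\in\overline\Omega\}$ does not meet $P$. Hence (a) also gives
\[
\|\widetilde T_i\|(A)\to0\qquad\text{and}\qquad\int\chi\,\|S-P\|\,d|\widetilde T_i|\to0 .
\]
In particular, $\|N_i-u_i\|_{L^1(\Omega)}\to0$. For $\zeta\in C^1_c(\Omega;P)$ and $Y(z)=\chi(z)\zeta(Pz)$, we have
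\[
\big|\mdiv_SY-\chi\,J_SP\,(\mdiv\zeta)(Pz)\big|\le C\big(\chi\|S-P\|+\mathbf 1_A\big)\|\zeta\|_{C^1}.
\]
Integrating and using (b), we get $|\int u_i\mdiv\zeta\,dy|\le o(1)\|\zeta\|_{C^1}$. By Lemma~\ref{lem:constancy}, $u_i\to\theta$ locally in measure on $\Omega$, and the same holds for $N_i$. As $N_i$ takes integer values and satisfies (c), $\theta$ is an integer congruent to $e$.
\end{proof}

\section{Convergence of time-discrete flows to integral Brakke flows}\label{sec:limit}

We now let $j\to\infty$. The initial cycle is allowed to depend on $j$, subject only to a bound on its mass. This is essential in Section~\ref{sec:morse}, where it is selected by a topological argument for each $j$. Placing the origin of time at $j$ produces eternal flows.

\begin{theo}[Convergence]\label{thm:limit}
Let $j\to\infty$ along a sequence, and let $T^j\in\Z$ with $\M(T^j)\le m$. Take either $a_j=0$ and $I=[0,\infty)$, or $a_j=j$ and $I=\R$. Then there are a subsequence and an enhanced flow $(\mu_t,T_t)_{t\in I}$ such that
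\[
\Psi_j(T^j,a_j+t)\to T_t\qquad\text{and}\qquad\|\Psi_j(T^j,a_j+t)\|\rightharpoonup\mu_t\qquad\text{for every }t\in I .
\]
The first convergence is in the flat norm and is locally uniform in $t$.
\end{theo}

\begin{proof}
We shift time by $a_j$ and use the notation of Subsection~\ref{sub:flow}. Each compact subset of $I$ is eventually contained in the range of Proposition~\ref{prop:estimates}.

\smallskip
\noindent{\bf Step 1:} We extract the limits. By \eqref{eq:mass}, \eqref{eq:holder} and the Arzel\`a--Ascoli theorem, a subsequence of $T^j_t$ converges locally uniformly to a flat-continuous path $T_t$.

A smooth function $\phi\ge0$ on $M$ satisfies $|\nabla\phi|^2\le2\phi\|\nabla^2\phi\|_\infty$. Therefore
\begin{equation}\label{eq:Bupper}
\cB^j_t(\phi)\le\frac14\int_{\{\phi>0\}}\frac{|\nabla\phi|^2}{\phi}\,d\|V^j_t\|\le C_\phi .
\end{equation}
Let $\phi:M\to[0,1]$ be smooth. By \eqref{eq:approxbrakke}, the function $q_j(t)=\|T^j_t\|(\phi)-C_\phi t$ is within $C_\phi/j$ of the nonincreasing function $\inf_{s\le t}q_j(s)$. We apply Helly's theorem to a countable dense set of such $\phi$. This gives a subsequence with $\|T^j_t\|\rightharpoonup\mu_t$ for every $t\in I$. By lower semicontinuity, $\|T_t\|\le\mu_t$. By \eqref{eq:taylor} and \eqref{eq:holder}, the cycles at the last grid time before $t$ have the same limits $T_t$ and $\mu_t$.

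\smallskip
\noindent{\bf Step 2:} We fix a time $t$, and a further subsequence along which $G^j_t$ is bounded. Decompose $Y\in C^1_c(\R^N;\R^N)$ along $M$ into its tangential and normal parts. For $S\subset T_xM$, the divergence of the normal part along $S$ is bounded by $C|Y|$. Hence \eqref{eq:residual} gives
\[
|\delta V^j_t(Y)|\le\int(|h^j_t|+C)|Y|\,d\|V^j_t\|+Cj^{-1}G^j_t\|Y\|_{C^1}.
\]
By Theorem~\ref{thm:integral}, every limit point of $V^j_t$ is integral and has weight $\mu_t$. An integral varifold is determined by its weight. So $V^j_t$ converges to an integral varifold $V_t$, and $[V_t]=T_t$.

The fields $h^j_t$ are bounded in $L^2(\|V^j_t\|)$. Every limit point of $h^j_t\|V^j_t\|$ is thus of the form $H\mu_t$, with $H\in L^2(\mu_t)$ tangent to $M$. By \eqref{eq:residual}, $\delta V_t(Y)=-\int H\cdot Y\,d\mu_t$ for all vector fields $Y$ on $M$. So $H$ is the mean curvature of $V_t$. Moreover, for every continuous $\phi\ge0$,
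\begin{equation}\label{eq:lsc}
\int\phi|H|^2\,d\mu_t\le\liminf_j\int\phi|h^j_t|^2\,d\|V^j_t\| .
\end{equation}

Let $\phi$ be smooth, and let $S(x)$ be the tangent plane of $V_t$ at $x$. Given $\eta>0$, choose a continuous field $Z$ with $\int|S(x)^\perp\nabla\phi-Z|^2\,d\mu_t<\eta^2$. By varifold convergence, $\int|S^\perp\nabla\phi-Z|^2\,dV^j_t<\eta^2$ for large $j$. Also $\int Z\cdot h^j_t\,d\|V^j_t\|\to\int Z\cdot H\,d\mu_t$. Using the Cauchy--Schwarz inequality and letting $\eta\to0$, we find
\[
\int S^\perp\nabla\phi\cdot h^j_t\,dV^j_t\to\int S(x)^\perp\nabla\phi\cdot H\,d\mu_t=\int\nabla\phi\cdot H\,d\mu_t ,
\]
where the last equality is \ref{V3}. Together with \eqref{eq:lsc}, this gives, for $\phi\ge0$,
\begin{equation}\label{eq:limsupB}
\limsup_j\cB^j_t(\phi)\le\cB_t(\phi):=\int\big(-\phi|H|^2+\nabla\phi\cdot H\big)\,d\mu_t .
\end{equation}

\smallskip
\noindent{\bf Step 3:} We integrate in time, now along the whole subsequence of Step 1. By \eqref{eq:mass} and Fatou's lemma, $\int_I\liminf_jG^j_t\,dt\le m$. So Step 2 applies for a.e.\ $t$, and $H\in L^2(d\mu_t\,dt)$ by \eqref{eq:lsc}.

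It remains to prove \eqref{eq:brakke}, and we may assume that $0\le\phi\le1$. For $\eta>0$ and a.e.\ $r$, we claim that
\[
\limsup_j\big(\cB^j_r(\phi_r)-\eta G^j_r\big)\le\cB_r(\phi_r).
\]
This is clear if the left-hand side is $-\infty$. Otherwise, by \eqref{eq:Bupper}, $G^j_r$ is bounded along a subsequence that realizes the upper limit, and \eqref{eq:limsupB} applies. Since \eqref{eq:Bupper} is a uniform upper bound, Fatou's lemma and \eqref{eq:mass} yield
\[
\limsup_j\int_s^t\cB^j_r(\phi_r)\,dr\le\int_s^t\cB_r(\phi_r)\,dr+\eta m .
\]
The other terms of \eqref{eq:approxbrakke} converge by Step 1 and dominated convergence. Letting $\eta\to0$ proves \eqref{eq:brakke}.
\end{proof}

\begin{remk}[Asymptotic behavior]\label{rem:asymptotic}
By \eqref{eq:brakke} with $\phi=1$, the mass $\mu_t(M)$ is nonincreasing. Since $H\in L^2(d\mu_t\,dt)$, there are times $t_i\to+\infty$ with $\int|H|^2\,d\mu_{t_i}\to0$. By \ref{V2}, a subsequence of $V_{t_i}$ converges to a stationary integral varifold of mass $\lim_{t\to+\infty}\mu_t(M)$. For an eternal flow the same holds as $t\to-\infty$.
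\end{remk}

\section{Flows of a sweepout, and existence of eternal flows}\label{sec:morse}

We now combine the continuity property \eqref{eq:continuous} with Theorem~\ref{thm:limit}. Let $\cP(I)$ be the metrizable space of continuous paths $I\to\Zf$, with the topology of locally uniform convergence. To view a time-discrete trajectory as an element of $\cP(I)$, we restrict it to $[0,2j]$, shift time by $a_j$, and extend it by constants. By \eqref{eq:mass} and \eqref{eq:holder}, all the paths obtained in this way from cycles of mass at most $m$ lie in one compact subset of $\cP(I)$.

We use the following elementary fact. Let $\cY_j$ be subsets of a compact metric space, and let $\cY$ be the set of all subsequential limits of points of $\cY_j$. Then $\cY$ is compact, and every neighborhood of $\cY$ contains $\cY_j$ for all large $j$.

\subsection{The flow of a family}
For a family $\Phi$, let $W(\Phi)$ be the infimum of $\max\M\circ\Phi'$ over the families $\Phi'$ homotopic to $\Phi$ in $\ZF$.

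\begin{theo}[Existence in families]\label{thm:family}
For every family $\Phi:\Lambda\to\ZF$ there is a compact set $\cY\subset\Lambda\times\cP([0,\infty))$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $(z,(T_t))\in\cY$, then $(T_t)$ is the path of an enhanced flow starting from $\Phi(z)$.
\item Every neighborhood of $\cY$ contains the graph of a continuous map $\Lambda\to\cP([0,\infty))$. In particular, the projection $\cY\to\Lambda$ is onto and induces an injection in \v Cech cohomology.
\item For some point of $\cY$, the flow in (i) can be chosen so that $\mu_t(M)\ge W(\Phi)$ for all $t\ge0$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $\cY_j$ be the graph of the continuous map $z\mapsto\Psi_j(\Phi(z),\cdot)$, and define $\cY$ as above. If $z_j\to z$, then $\Phi(z_j)\to\Phi(z)$ in $\ZF$. Hence the limit flow of Theorem~\ref{thm:limit} has $T_0=\Phi(z)$ and $\mu_0=\|\Phi(z)\|$. This proves (i).

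The first claim in (ii) holds by construction, and it implies that the projection is onto. Suppose that the pull-back of a \v Cech class of $\Lambda$ vanishes on $\cY$. Then it vanishes on a neighborhood of $\cY$, hence on some graph $\cY_j$. As $\cY_j$ projects homeomorphically onto $\Lambda$, the class is zero.

For (iii), note that $\Psi_j(\Phi(\cdot),2j)$ is homotopic to $\Phi$. So there is $z_j$ with $\M(\Psi_j(\Phi(z_j),2j))\ge W(\Phi)$. By \eqref{eq:mass}, this trajectory has mass at least $W(\Phi)-C/j$ on $[0,2j]$. We conclude by Theorem~\ref{thm:limit}.
\end{proof}

\subsection{Eternal flows and the volume spectrum}
Let $\mathrm{ev}:\cP(\R)\to\Zf$ be the evaluation at time $0$.

\begin{theo}[Eternal flows detect every class]\label{thm:attractor}
Let $\alpha\in H^*(\Zf)$ with $\omega(\alpha)<\infty$. There is a compact set $\cY\subset\cP(\R)$, consisting of paths of eternal enhanced flows with mass at most $\omega(\alpha)$, such that $\mathrm{ev}^*\alpha$ is nonzero on every neighborhood of $\cY$. One of these flows has constant mass $\omega(\alpha)$.
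\end{theo}

\begin{proof}
Choose families $\Phi_j:\Lambda_j\to\ZF$ on finite complexes with $\Phi_j^*\alpha\ne0$ and $\max\M\circ\Phi_j\le\omega(\alpha)+1/j$. Define the continuous maps
\begin{equation}\label{eq:gamma}
\gamma_j:\Lambda_j\to\cP(\R),\qquad\gamma_j(z)(t)=\Psi_j(\Phi_j(z),j+t)\quad\text{for }|t|\le j .
\end{equation}
Let $\cY_j=\gamma_j(\Lambda_j)$, and define $\cY$ as above. By Theorem~\ref{thm:limit} and \eqref{eq:mass}, each element of $\cY$ is the path of an eternal enhanced flow of mass at most $\omega(\alpha)$.

Let $U$ be a neighborhood of $\cY$. For large $j$, the map $\gamma_j$ takes its values in $U$. Since $\mathrm{ev}\circ\gamma_j$ is homotopic to $\Phi_j$, we have $\gamma_j^*\mathrm{ev}^*\alpha\ne0$. So $\mathrm{ev}^*\alpha$ is nonzero on $U$.

Finally, the family $\Psi_j(\Phi_j(\cdot),2j)$ detects $\alpha$, so one of its slices has mass at least $\omega(\alpha)$. By \eqref{eq:mass}, the mass of the corresponding trajectory is within $C/j$ of $\omega(\alpha)$ on $[0,2j]$. A limit of these trajectories has constant mass $\omega(\alpha)$.
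\end{proof}

\begin{remk}
A flow of constant mass has $H=0$. The last assertion therefore recovers Almgren's theorem~\cite{Alm65} that $\omega(\alpha)$ is the mass of a stationary integral varifold.
\end{remk}

\subsection{Eternal flows through prescribed points}

\begin{theo}[Interpolation]\label{thm:points}
Let $p\ge1$ and $(y_1,t_1),\dots,(y_p,t_p)\in M\times\R$. There is an eternal enhanced flow that passes through all these points and satisfies
\[
\sup_t\mu_t(M)\le\omega_p\le C(M)\,p^{(n-k)/n}.
\]
Conversely, for every $p$ there are $p$ points of $M\times\R$ such that every eternal integral Brakke flow passing through them satisfies $\sup_t\mu_t(M)\ge c(M)\,p^{(n-k)/n}$, where $c(M)>0$.
\end{theo}

\begin{proof}
We take $\alpha=\lambda^p$ and use the maps $\Phi_j$ and $\gamma_j$ of \eqref{eq:gamma}. Every limit of the trajectories $\gamma_j(z_j)$ has mass at most $\omega_p$, and $\omega_p$ satisfies \eqref{eq:guth}.

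\smallskip
\noindent{\bf Step 1:} We find flows that pass near the points. Fix a large integer $l$. Let $\chi_i:M\to[0,1]$ be continuous, equal to $1$ on $B^M_{1/l}(y_i)$ and supported in $B^M_{2/l}(y_i)$. Let $c>0$ be the smallest of the constants that \ref{W1} assigns to the balls $B^M_{1/l}(y_i)$. For $j\ge\max_i|t_i|$, the sets
\[
U_i=\big\{z\in\Lambda_j:\ \|\gamma_j(z)(t_i)\|(\chi_i)<c\big\},\qquad i=1,\dots,p,
\]
are open by \eqref{eq:continuous}. The family $z\mapsto\gamma_j(z)(t_i)$ is homotopic to $\Phi_j$. Hence $\Phi_j^*\lambda$ vanishes on $U_i$ by \ref{W1}. If the sets $U_i$ covered $\Lambda_j$, the cup power $\Phi_j^*\lambda^p$ would vanish. So there is a point $z^l_j$ outside all of them.

By Theorem~\ref{thm:limit}, a subsequence of the trajectories $\gamma_j(z^l_j)$ converges to an eternal flow $(\mu^l_t)$ with $\mu^l_{t_i}(\chi_i)\ge c$. This flow passes through points $(y^l_i,t_i)$ with $d(y^l_i,y_i)\le2/l$.

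\smallskip
\noindent{\bf Step 2:} We let $l\to\infty$. Let $\rho=1/q$, where $q$ is an integer with $1/\rho_0\le q\le l$. By \ref{V4},
\[
\mu^l_{t_i-c_1\rho^2}\big(B^M_{3\rho}(y_i)\big)\ge c_2\rho^k\qquad\text{for }i=1,\dots,p .
\]
For each $l$, these are finitely many lower bounds on open sets. So we can choose increasing indices $j_l$ such that the trajectory $\gamma_{j_l}(z^l_{j_l})$ satisfies all of them with $c_2/2$ in place of $c_2$. Applying Theorem~\ref{thm:limit} to this diagonal sequence, we obtain an eternal enhanced flow with
\[
\mu_{t_i-c_1\rho^2}\big(\overline{B^M_{3\rho}(y_i)}\big)>0\qquad\text{for all }i\text{ and all }\rho=1/q\le\rho_0 .
\]
This flow passes through every $(y_i,t_i)$.

\smallskip
\noindent{\bf Step 3:} We prove the lower bound. There is $c'=c'(M)\in(0,\rho_0]$ such that, for every $p$, $M$ contains $p$ disjoint balls $B^M_\rho(y_i)$ of radius $\rho=c'p^{-1/n}$. By \ref{V4}, a flow passing through all the points $(y_i,0)$ has
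\[
\mu_{-c_1\rho^2}(M)\ge p\,c_2\rho^k=c_2(c')^kp^{(n-k)/n}.\qedhere
\]
\end{proof}

\begin{remk}
Suppose that $y_1$ does not lie on the support of any stationary integral varifold of mass at most $\omega_p$. Then the flow of Theorem~\ref{thm:points} has nonconstant mass. Indeed, otherwise $V_t$ would be stationary for a.e.\ $t$. By \ref{V4}, \ref{V2} and the monotonicity formula, a limit of these varifolds would contain $y_1$ in its support. By Remark~\ref{rem:asymptotic}, the flow therefore joins two stationary integral varifolds of different masses, the second of which may be zero.
\end{remk}

\subsection{Connecting orbits with a prescribed limit}
Let $\Sigma\subset M$ be a closed embedded minimal submanifold of dimension $k$, viewed as an element of $\Z$. It is \emph{nondegenerate} if it has no nonzero Jacobi field. It is a \emph{strict local minimizer} if there is $\delta>0$ such that $\M(T)>\M(\Sigma)$ whenever $0<\F(T-\Sigma)\le\delta$. See~\cite{Wh94} for the relation between local minimality and strict stability.

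\begin{theo}[Connecting orbits]\label{thm:orbit}
Let $\Sigma$ be a nondegenerate strict local minimizer. Assume that there is a family $\Phi:[0,1]\to\ZF$ with $\Phi(0)=\Sigma$, $\Phi(1)\ne\Sigma$ and $\M(\Phi(1))\le\M(\Sigma)$. Then there is an eternal enhanced flow such that $T_t\to\Sigma$ and $\mu_t\rightharpoonup\|\Sigma\|$ as $t\to+\infty$, and
\[
\M(\Sigma)<\lim_{t\to-\infty}\mu_t(M)\le\max\M\circ\Phi .
\]
\end{theo}

\begin{proof}
Let $A=\M(\Sigma)$ and $U=\{T:\F(T-\Sigma)<\delta\}$. By compactness and lower semicontinuity, there is $\beta>0$ such that $\M\ge A+2\beta$ on the sphere $\{\F(\cdot-\Sigma)=\delta\}$. For the same reason,
\begin{equation}\label{eq:minimizing}
T_i\in\overline U\ \text{ and }\ \limsup_i\M(T_i)\le A\qquad\Longrightarrow\qquad\F(T_i-\Sigma)\to0 .
\end{equation}
Note that $\Phi(1)\notin\overline U$.

\smallskip
\noindent{\bf Step 1:} We construct an eternal flow for each $\eta\in(0,\beta)$. By \eqref{eq:mass}, for large $j$ the trajectories from $\Phi(0)$ and $\Phi(1)$ have mass less than $A+\eta$ on $[0,2j]$. They do not meet the sphere. The path $z\mapsto\Psi_j(\Phi(z),j)$ therefore starts in $U$ with mass less than $A+\eta$, and ends outside $U$. The mass is continuous along this path. So there is $z_j$ such that $\Psi_j(\Phi(z_j),j)$ lies in $U$ and has mass exactly $A+\eta$.

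By \eqref{eq:mass} again, the trajectory from $\Phi(z_j)$ stays in $U$ on $[j,2j]$. Theorem~\ref{thm:limit} with $a_j=j$ gives an eternal enhanced flow such that
\[
\mu_t(M)\le\max\M\circ\Phi\ \text{ for all }t,\qquad\mu_0(M)=A+\eta,\qquad T_t\in\overline U\ \text{ for }t\ge0 .
\]

\smallskip
\noindent{\bf Step 2:} We identify its forward limit when $\eta$ is small. By Remark~\ref{rem:asymptotic}, along a sequence of times tending to $+\infty$, $V_t$ converges to a stationary integral varifold $V^\eta$ of mass at most $A+\eta$. We may assume that $T_t$ converges along the same times to a cycle $T^\eta\in\overline U$, and then $\|T^\eta\|\le\|V^\eta\|$.

Let $\eta\to0$. By \eqref{eq:minimizing}, $T^\eta\to\Sigma$. Every limit of $\|V^\eta\|$ thus dominates $\|\Sigma\|$ and has mass at most $A$, so it equals $\|\Sigma\|$. By \ref{V2}, $V^\eta\to|\Sigma|$. By Allard's regularity theorem~\cite{Al72}, for small $\eta$ the varifold $V^\eta$ is a minimal graph of multiplicity one over $\Sigma$, which converges smoothly to $\Sigma$. As $\Sigma$ is nondegenerate, $V^\eta=|\Sigma|$ for small $\eta$.

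Fix such an $\eta$. Then $\mu_t(M)\to A$ as $t\to+\infty$. Since $\|T_t\|\le\mu_t$, property \eqref{eq:minimizing} gives $T_t\to\Sigma$, and hence $\mu_t\rightharpoonup\|\Sigma\|$. Finally, $\mu_t(M)\ge A+\eta$ for $t\le0$.
\end{proof}

\appendix

\section{Two lemmas on functions in Euclidean space}

The first lemma provides the test fields used in Step 1 of the proof of Theorem~\ref{thm:integral}. They expand a set of small measure at a definite rate, contract nowhere, and move points very little.

We use the following case of a theorem of Caffarelli, Nirenberg and Spruck~\cite[Section 7]{CNS}. Let $B\subset\R^k$ be a ball, with $k\ge2$, and let $\psi(y,q)$ be smooth on $\overline B\times\R^k$ with $0<\psi\le1$. Then the problem
\[
\det D^2w=\psi(y,\nabla w)\ \text{ in }B,\qquad w=0\ \text{ on }\partial B,
\]
has a strictly convex solution $w\in C^\infty(\overline B)$. The subsolution required by that theorem is the quadratic function with Hessian $I$ that vanishes on $\partial B$.

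\begin{lemma}\label{lem:expand}
Let $E\subset\overline B_r\subset\R^k$ be compact, and let $a>\mathcal L^k(E)$. There is a smooth map $\xi:\overline B_r\to\R^k$ with symmetric differential such that
\[
0\le D\xi\le I,\qquad|\xi|\le C(k)\,a^{1/k},\qquad\mdiv\xi\ge\tfrac12\ \text{ on }E .
\]
\end{lemma}

\begin{proof}
By scaling we may take $r=1$. We may also assume that $a$ is smaller than a constant depending only on $k$, since otherwise $\xi(y)=y$ works. Choose a smooth function $f:\R^k\to(0,1]$ with $f=1$ on $E$ and $\int f\le a$. If $k=1$, take $\xi(y)=\int_0^yf$.

If $k\ge2$, let $w$ be a smooth strictly convex solution of
\[
\det D^2w(y)=f\big(y+\nabla w(y)\big)\ \text{ in }B_4,\qquad w=0\ \text{ on }\partial B_4 .
\]
The map $F=\mathrm{id}+\nabla w$ is a diffeomorphism of $B_4$ onto its image, and $\det DF\ge1$. Hence
\[
\mathcal L^k\big(\nabla w(B_4)\big)=\int_{B_4}f\circ F\le\int_{B_4}(f\circ F)\det DF\le a .
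\]
Let $b=-\min w$. For $|q|<b/8$, the function $w(y)-q\cdot y$ attains its minimum inside $B_4$. So $\nabla w(B_4)\supset B_{b/8}$, and $b\le C(k)a^{1/k}$. Since $w$ is convex and $-b\le w\le0$, we have $|\nabla w|\le b/2$ on $\overline B_2$. As $a$ is small, $b/2<1$, and $F(B_2)\supset\overline B_1$ by a degree argument.

Define $\xi=\nabla w\circ F^{-1}$ on $\overline B_1$. Then $|\xi|\le b/2$. The matrix
\[
D\xi\circ F=D^2w\,(I+D^2w)^{-1}
\]
is symmetric, with eigenvalues in $(0,1)$. If $F(y)\in E$, then $\det D^2w(y)=1$. So $D^2w(y)$ has an eigenvalue at least $1$, and $D\xi(F(y))$ has an eigenvalue at least $\frac12$.
\end{proof}

The second lemma is a form of Allard's strong constancy lemma~\cite{Al86}. We include the short proof by singular integrals, as in~\cite{DR}.

\begin{lemma}\label{lem:constancy}
Let $\Omega\subset\R^k$ be an open ball. Let $(u_i)$ be bounded in $L^1(\Omega)$ and converge in distributions to a constant $\theta$. Assume that
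\[
\Big|\int u_i\mdiv\zeta\Big|\le\e_i\|\zeta\|_{C^1}\qquad\text{for all }\zeta\in C^1_c(\Omega;\R^k),
\]
where $\e_i\to0$. Then $u_i\to\theta$ locally in measure.
\end{lemma}

\begin{proof}
By the Hahn--Banach and Riesz theorems, $\nabla u_i=\mdiv\sigma_i+b_i$ in $\Omega$, where $\sigma_i$ and $b_i$ are matrix-valued and vector-valued measures whose total variations tend to $0$. Fix $\psi\in C^\infty_c(\Omega)$ and let $w_i=\psi(u_i-\theta)$. Then, in $\R^k$,
\[
\nabla w_i=\mdiv(\psi\sigma_i)+\beta_i,\qquad\beta_i=\psi b_i-\sigma_i\nabla\psi+(u_i-\theta)\nabla\psi .
\]
The measures $\beta_i$ are bounded, are supported in a fixed compact set, and converge weakly to $0$. We mollify this identity at a scale tending to $0$ so fast that $w_i$ changes by $o(1)$ in $L^1$. We may thus assume that all its terms are smooth.

Let $\mathcal N$ be the fundamental solution of the Laplacian. Since $w_i$ has compact support,
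\[
w_i=\sum_{a,b}\partial_a\partial_b\mathcal N*(\psi\sigma_i)_{ab}+\sum_a\partial_a\mathcal N*(\beta_i)_a .
\]
The first sum tends to $0$ in measure, by the weak $(1,1)$ estimate for Calder\'on--Zygmund operators. The second sum tends to $0$ in $L^1_{\rm loc}$, because $\nabla\mathcal N$ can be approximated in $L^1_{\rm loc}$ by continuous kernels. Hence $w_i\to0$ in measure on $\Omega$.
\end{proof}

\end{document}
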